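\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\setlist[enumerate]{label=\textup{(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\FI}{\mathbf{FI}}
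\newcommand{\two}{\mathbf{2}}
\newcommand{\defn}[1]{\textit{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}

\title[Noetherianity for systems of ideals]{Noetherianity for systems of ideals\\ parametrized by relational structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Laudone and Snowden attach a system of polynomial rings to a category of finite combinatorial structures. They prove that it is noetherian if the structures can be totally ordered in such a way that monomials are well-quasi-ordered. We show that, for any class of finite relational structures and their embeddings, the system is noetherian if and only if its squarefree monomials are well-quasi-ordered. No order need be assumed. We also determine when a polynomial ring is noetherian up to a group permuting its variables: this happens exactly when the number of orbits on $n$-element sets of variables is at most exponential in $n$. Along the way we prove Pouzet's conjecture on labeled well-quasi-orders for arbitrary relational structures, and the conjecture of Braunfeld and Laskowski on monadically NIP homogeneous structures.
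\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Fix a field $k$. By a theorem of Cohen \cite{Cohen}, the ideals of $k[x_1,x_2,\ldots]$ that are stable under all permutations of the variables satisfy the ascending chain condition (ACC). Laudone and Snowden \cite{LS} extended this to variables that carry a combinatorial structure. We begin by recalling their result.

An \defn{$\FI$-concrete category} is a category $\cC$ with a faithful conservative functor $A \mapsto |A|$ to finite sets and injections. Put $R_A=k[x_i]_{i \in |A|}$. An \defn{ideal system} is a family of ideals $I_A \subset R_A$ that is respected by all morphisms, and $R=R(\cC)$ is \defn{noetherian} if ideal systems satisfy ACC.

For a quasi-order $Q$, let $\cC[Q]$ consist of the pairs $(A,\alpha)$ with $\alpha \colon |A| \to Q$. We write $(A,\alpha) \le (B,\beta)$ if some morphism $\phi \colon A \to B$ satisfies $\alpha(i) \le \beta(\phi(i))$ for all $i$. Thus $\cM(\cC)=\cC[\bN]$ describes divisibility of monomials up to symmetry. If $\two$ is the chain $\{0<1\}$, then $\cC[\two]$ does the same for squarefree monomials. One calls $\cC$ a \defn{G-category} if $\cM(\cC)$ is a well-quasi-order (wqo) and the sets $|A|$ have total orders that every morphism preserves. A \defn{QG-category} is one that receives an essentially surjective functor, compatible with underlying sets, from a G-category. The main theorem of \cite{LS} (Theorem~2.9 there) states that $R(\cC)$ is noetherian for every QG-category.

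This criterion is only sufficient, and applying it takes two steps: one must invent suitable orders, and then prove a Kruskal-type theorem for the ordered, weighted objects. The purpose of this paper is to show that, for structures and their embeddings, both steps can be carried out as soon as an obviously necessary condition holds.

\subsection{Ideal systems}

Call $\cC$ \defn{relational} if its objects form a class of finite relational structures and its morphisms are all the embeddings between them. The signature may be infinite, the arities may be unbounded, and the class need not be closed under substructures. Finite sets, ordered sets, boron trees, permutation classes, and the categories attached to permutation groups in \cite{LS} are all of this kind.

We say that $\cC$ \defn{admits Higman orders} if one can choose a total order on each $|A|$ so that, for every wqo $Q$, the $Q$-labeled objects are wqo when compared using only the order-preserving morphisms. The following is our main theorem.

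\begin{theorem} \label{thm:sys}
For a relational category $\cC$, the following are equivalent:
\begin{enumerate}
\item $\cC[\two]$ is wqo.
\item $\cM(\cC)$ is wqo.
\item $\cC$ admits Higman orders.
\item $\cC$ is a QG-category.
\item $R(\cC)$ is noetherian.
\item Systems of radical ideals in $R(\cC)$ satisfy ACC.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(e) removes the order from the theorem of \cite{LS} and replaces monomials by squarefree monomials. Under the same hypothesis we obtain noetherianity for finitely generated modules, for several sets of variables, and over any noetherian coefficient ring (Proposition~\ref{prop:modules}).

Theorem~\ref{thm:sys} is false for general $\FI$-concrete categories (Example~\ref{ex:levels}). We do not know whether (b) implies (e) in that generality, though we prove this for ideal systems generated in bounded degree (Proposition~\ref{prop:bounded}).

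\subsection{Equivariant ideals}

Let $\Gamma$ be a group of permutations of a set $\Omega$, and put $k[\Omega]=k[x_i]_{i \in \Omega}$. The \defn{canonical structure} on $\Omega$ has a relation for each orbit of $\Gamma$ on each $\Omega^n$. Its finite substructures form a relational category $\cC(\Gamma,\Omega)$. As in \cite{LS}, let $\cM$ be the poset of orbits of monomials under divisibility, and $\cM^{\circ}$ the poset of orbits of finite subsets of $\Omega$ under inclusion. The group is \defn{oligomorphic} if it has finitely many orbits on each $\Omega^n$. A structure is \defn{monadically NIP} if no expansion of a model of its theory by unary predicates has the independence property; \S\ref{ss:nip} lists all that we need about this notion.

\begin{theorem} \label{thm:eq}
For a permutation group $(\Gamma,\Omega)$, the following are equivalent:
\begin{enumerate}
\item $\cM^{\circ}$ is wqo.
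\item $\cM$ is wqo.
\item $\Gamma$ is oligomorphic and its canonical structure is monadically NIP.
\item $\cC(\Gamma,\Omega)$ admits Higman orders.
\item The $\Gamma$-stable ideals of $k[\Omega]$ satisfy ACC.
\item The $\Gamma$-stable radical ideals of $k[\Omega]$ satisfy ACC.
\item For some $c$, and all $n$, there are at most $c^n$ orbits on $n$-element subsets of $\Omega$.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(b) answers \cite[Question~3.8]{LS}, and (a)$\Rightarrow$(g) answers the question of Oudrar and Pouzet recorded in \cite[Remark~3.7]{LS}. Condition (g) reduces noetherianity to counting.

\begin{example}
The principal example in \cite{LS} is the automorphism group of the universal boron tree. Its orbits on $n$-element sets correspond to trees with $n$ leaves whose internal vertices have valence three. There are at most $4^n$ of these, so the polynomial ring is equivariantly noetherian. The automorphism group of the generic pair of total orders has $n!$ orbits on $n$-element sets, so for this group even radical ideals fail ACC.
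\end{example}

\subsection{Combinatorial consequences}

Pouzet \cite{Pouzet1} asked whether a hereditary class of finite relational structures that is wqo with two incomparable labels is wqo with any finite number of labels. He later conjectured that it is wqo with labels from any wqo; see \cite[\S 1]{DMT} for the history. The implication (a)$\Rightarrow$(c) of Theorem~\ref{thm:sys} proves this conjecture in every signature, and without assuming heredity.

The equivalence of (a), (c) and (g) in Theorem~\ref{thm:eq} is Conjecture~1 of Braunfeld and Laskowski \cite{BL}, which extends a question of Macpherson \cite[Question~2.2.7]{Macpherson}. They proved (g)$\Rightarrow$(c).

\subsection{Related work}

The closest earlier results, and the sources of the ideas used here, are as follows.
\begin{itemize}
\item Ghosh and Lasota \cite{GL} prove an equivariant basis theorem over noetherian rings, for monoids of self-embeddings of a structure. They assume an invariant total order and that monomials are wqo, and they show that the second assumption is necessary. They observe that a conjecture of Pouzet on ordered expansions would make the first one superfluous. Theorem~\ref{thm:sys} proves a version of that conjecture for classes of finite structures.
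\item Dumas and Lopez \cite{DL} show that a class of graphs of bounded clique-width that is wqo with two labels remains so with arbitrary labels and suitable total orders. Duron, M\"ahlmann and Toru\'nczyk \cite{DMT} show that the bound on clique-width is automatic for hereditary classes. With \cite{LS}, this gives noetherianity for hereditary classes of graphs that are wqo with two labels. Like \cite{DMT}, who credit the suggestion to Simon, we pass through monadic NIP and then a tree decomposition. Those papers use tools specific to graphs, and we do not rely on their results.
\item Our one substantial external input is the characterization of monadic NIP in \cite{BL}, which builds on work of Shelah. The partitions in \S\ref{s:pieces} are definable analogs of the decompositions in \cite{BS,BL}. Growth rates in the monadically stable case were studied in \cite{Braunfeld}.
\item The use of balanced partitions in Proposition~\ref{prop:split} follows a standard scheme for bounding graph widths; see \cite{OS}. Proposition~\ref{prop:wqo} nests the minimal bad sequence argument of \cite{NW}, in the manner of Friedman's gap theorem \cite{Simpson}. The idea of obtaining an $\omega$-categorical structure from a wqo class, used in Lemma~\ref{lem:limit}, goes back to Pouzet \cite{Pouzet2}.
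\end{itemize}

\subsection{Outline}

In \S\ref{s:prelim} we fix conventions. In \S\ref{s:nec} we show that monadic NIP holds if $\cM^{\circ}$ is wqo. In \S\ref{s:pieces} we use monadic NIP to cut $\Omega$ recursively into pieces of finitely many kinds, and in \S\ref{s:trees} we use these pieces to construct Higman orders. The two theorems are deduced in \S\ref{s:noeth}.

\section{Preliminaries} \label{s:prelim}

\subsection{Well-quasi-orders}

A sequence $q_1,q_2,\ldots$ in a quasi-order is \defn{bad} if there are no $i<j$ with $q_i \le q_j$. A wqo is a quasi-order without infinite bad sequences. We use the following standard facts. In a wqo, every infinite sequence has an infinite weakly increasing subsequence, and descending chains of lower sets stabilize. Finite products of wqo's are wqo (Dickson), and so are finite words over a wqo (Higman). Finally, a wqo has finitely many maximal directed lower sets, and they cover it. We call them its \defn{components}.

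\subsection{Oligomorphic groups} \label{ss:olig}

See \cite{Cameron} for background. The canonical structure of an oligomorphic group is $\omega$-categorical and eliminates quantifiers. The countable model of its theory has the same finite substructures. Passing to this model and its automorphism group therefore does not affect conditions (a)--(d) or (g) of Theorem~\ref{thm:eq}. These conditions hold trivially when $\Omega$ is finite.

\emph{Until the end of \S\ref{s:trees}, $\Omega$ is a countably infinite $\omega$-categorical structure and $\Gamma=\Aut(\Omega)$.} For a finite set $B$, let $\Gamma_B$ be its pointwise stabilizer. Two tuples have the same type over $B$ if and only if they are $\Gamma_B$-conjugate, and a relation is $B$-definable if and only if it is $\Gamma_B$-invariant. ``Definable'' allows parameters. We sometimes work in a large saturated and homogeneous elementary extension $\MM$, where the same statements hold for $\Aut(\MM/B)$. Every countable family of elements of $\MM$ has a copy in $\Omega$.

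\subsection{Monadic NIP} \label{ss:nip}

A sequence of finite tuples is \defn{indiscernible over $E$} if any two increasing finite subsequences of equal length have the same type over $E$. We omit $E$ when it is empty. Two sequences are \defn{mutually indiscernible} if each is indiscernible over the other. A point $c$ \defn{cuts} an indiscernible sequence if the sequence is not indiscernible over $c$.

\begin{theorem}[Braunfeld--Laskowski] \label{thm:BL}
If $\Omega$ is monadically NIP, then $\bQ$-indexed sequences in $\MM$ have the following properties.
\begin{itemize}
\item[\textup{(T)}] An indiscernible sequence that is cut by no point of a set $E$ is indiscernible over $E$.
\item[\textup{(D)}] No point cuts both of two mutually indiscernible sequences.
\end{itemize}
If $\Omega$ is not monadically NIP, then there are a formula $\varphi$, tuples $a_s$ and $b_t$, and points $c_{s,t}$, for $s,t \in \bQ$, such that $\varphi(a_s,b_t,c_{s',t'})$ holds if and only if $(s,t)=(s',t')$. In this case there is an $m$ such that $\Gamma$ has at least $\lfloor n/m \rfloor!$ orbits on $n$-element sets for all large $n$.
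\end{theorem}

This is contained in Theorems~1.1 and~1.2 of \cite{BL}, in their corrected form. Property (T) is endless indiscernible triviality, (D) is dp-minimality (see \cite[Chapter~4]{Simon}), and the configuration is called coding on tuples. We absorb any parameters of $\varphi$ into the $a_s$. We make no use of the claim on labeled wqo that was withdrawn in the corrigenda to \cite{BL}.

\section{A necessary condition} \label{s:nec}

In this section we prove the following result.

\begin{theorem} \label{thm:nec}
If $\cM^{\circ}$ is wqo then $\Omega$ is monadically NIP.
\end{theorem}

The plan is to encode graphs of large girth as subsets of $\Omega$. Since we have no labels, an element of $\Gamma$ need not respect the roles that points play in the encoding. We first develop a notion of adjacency that it must respect.

\subsection{Movable sets}

Let $(z_m)_{m \in \bZ}$ be an indiscernible sequence of tuples with finite coordinate set $\Lambda$. A \defn{word} $S_1 | \cdots | S_r$ is a list of disjoint subsets of $\Lambda$. To \defn{realize} it, choose $m_1<\cdots<m_r$ and form the tuple, indexed by $\bigcup S_j$, that takes its coordinates in $S_j$ from $z_{m_j}$. Two words with the same union are \defn{equivalent}, written $\approx$, if realizations of them within a finite interval of $\bZ$ have the same type over all the $z_m$ outside that interval.

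By indiscernibility, the choices made do not matter. Equivalence is preserved when the same coordinates are deleted from both words. It is also preserved when a consecutive subword is replaced by an equivalent one. We call $S \subset \Lambda$ \defn{movable} if $\Lambda \approx (\Lambda \setminus S) | S$. Clearly $\emptyset$ and $\Lambda$ are movable.

\begin{lemma} \label{lem:lattice}
Unions and intersections of movable sets are movable.
\end{lemma}

\begin{proof}
Let $S$ and $T$ be movable. Use movability of $S$, and then that of $T$ within each letter, to get
\[
\Lambda \approx (\Lambda \setminus (S \cup T)) \,|\, (T \setminus S) \,|\, (S \setminus T) \,|\, (S \cap T).
\]
Deleting $S \cap T$ shows that the first three letters can be merged, so $S \cap T$ is movable. Deleting the first letter shows that the last three can be merged, so $S \cup T$ is movable.
\end{proof}

\subsection{Linking points}

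For the rest of this section, suppose that $\Omega$ is not monadically NIP. Fix an integer $K \ge 2$, and order $[K] \times \bQ$ lexicographically. We say that $v=(j,t)$ has \defn{strand} $j$ and \defn{time} $t$, and we write $v+s=(j,t+s)$.

By Theorem~\ref{thm:BL}, the product Ramsey theorem and compactness, there are tuples $a_v$, $b_w$ and points $c_{v,w}$ in $\Omega$, for $v,w \in [K] \times \bQ$, with the following two properties. First, $\varphi(a_v,b_w,c_{v',w'})$ holds exactly when $(v,w)=(v',w')$. In particular, the $c_{v,w}$ are distinct. To state the second, call the formal expressions $a_v^{\alpha}$, $b_w^{\beta}$ and $c_{v,w}$ \defn{symbols}, where superscripts denote coordinates. Their \defn{kinds} are $a^{\alpha}$, $b^{\beta}$ and $c$; we call $v$ a \defn{left index} and $w$ a \defn{right index}. Then:
\begin{equation} \label{eq:array}
\parbox{0.82\textwidth}{The type of a tuple named by symbols depends only on their kinds, the order relations among the left indices, and those among the right indices.}
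\end{equation}
The lengths of $a_v$ and $b_w$ do not depend on $K$.

A finite set $\Lambda$ of symbols gives an indiscernible sequence: shift all times by the integer multiples of a sufficiently large constant. We may thus speak of movable subsets of $\Lambda$, and the constant is irrelevant. If $S$ is movable in $\Lambda$ and $\Lambda' \subset \Lambda$, then $S \cap \Lambda'$ is movable in $\Lambda'$.

\begin{lemma} \label{lem:link}
There is $\delta \in \{0,\frac14\}$ with the following property. Suppose that $\Lambda$ contains $c_{v,w}$, $c_{v+\delta,w'}$, and all coordinates of $a_v$, $a_{v+\delta/2}$, $a_{v+\delta}$, $b_w$ and $b_{w'}$. Then every movable subset of $\Lambda$ that contains $c_{v,w}$ also contains $c_{v+\delta,w'}$. The same holds with left and right exchanged, for some $\epsilon \in \{0,\frac14\}$ in place of $\delta$.
\end{lemma}

\begin{proof}
First consider the set $\Lambda_0=a \cup b \cup \{c\}$ of symbols in a triple $(a_v,b_w,c_{v,w})$. Equivalence of words in $\Lambda_0$ does not depend on $v$ and $w$. The formula $\varphi$ shows that
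\begin{equation} \label{eq:stuck}
\Lambda_0 \not\approx a \,|\, (b \cup \{c\}).
\end{equation}
Using Lemma~\ref{lem:lattice}, let $U$ be the least movable set containing $c$, and let $U'$ be the greatest movable subset of $U$ not containing $c$. Put $C=U \setminus U'$. Every movable set either contains $C$ or misses it, and
\begin{equation} \label{eq:three}
\Lambda_0 \approx (\Lambda_0 \setminus U) \,|\, C \,|\, U'.
\end{equation}
If $C$ contains a coordinate $a^{\alpha}$, take $\delta=0$. A movable set that contains $c_{v,w}$ then contains $a_v^{\alpha}$, and hence $c_{v,w'}$.

Now suppose $C \cap a=\emptyset$, and take $\delta=\frac14$. Assume that a movable set $S \subset \Lambda$ contains $c_{v,w}$ but not $c_{v+\delta,w'}$. Then $S$ contains the copy $C_1$ of $C$ attached to the first of these symbols, and misses the copy $C_2$ attached to the second. Let $P$ and $P'$ be the sets of coordinates of $a_{v+\delta/2}$ inside and outside of $S$. Deleting coordinates gives, in $\Lambda$,
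\[
P' \cup P \approx P'|P, \qquad C_1 \cup P' \approx P'|C_1, \qquad P \cup C_2 \approx C_2|P.
\]
Since $v<v+\delta/2<v+\delta$, property \eqref{eq:array} turns these into the following equivalences in $\Lambda_0$:
\[
a \approx P'|P, \qquad C|P' \approx P'|C, \qquad P|C \approx C|P.
\]
Hence $C|a \approx C|P'|P \approx P'|P|C \approx a|C$, and so $C$ commutes with every subset of $a$. By \eqref{eq:array}, we also have $a' \cup b' \approx a'|b' \approx b'|a'$ for all $a' \subset a$ and $b' \subset b$. Write $\Lambda_0 \setminus U=a^- \cup b^-$ and $U'=a^+ \cup b^+$. Then
\[
\Lambda_0 \approx a^-|b^-|C|a^+|b^+ \approx a^-|a^+|b^-|C|b^+ \approx a \,|\, (b \cup \{c\}),
\]
where the last step uses the restrictions of \eqref{eq:three} to $a$ and to $b \cup \{c\}$. This contradicts \eqref{eq:stuck}.
\end{proof}

\subsection{Proof of the theorem}

Suppose that $\cM^{\circ}$ is wqo. We obtain a contradiction by bounding $K$.

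\textit{Step 1: encoding graphs.} Put $p=\binom{K}{2}$, and index the two-element subsets of $[K]$ by $\bZ/p$. For $n \ge 1$, define a graph $G_n$ on $[K] \times \bZ$ as follows. Join each vertex $v$ to $v+1$. For each $q \in \bZ$, add a \defn{rung} from $(j,qn)$ to $(j',qn)$, where $\{j,j'\}$ has index $q \bmod p$. All degrees are at most three. Every cycle uses at least two rungs, and so has length greater than $n$.

For an edge $e=\{v,w\}$, let $\Lambda(e)$ consist of
\[
c_{v,v}, \qquad c_{w,w}, \qquad c_{v+\delta,w-\epsilon}, \qquad c_{w+\delta,v-\epsilon},
\]
together with the coordinates of $a_{u+s\delta}$ and $b_{u-s\epsilon}$ for $u \in \{v,w\}$ and $s \in \{0,\frac12,1\}$. By Lemma~\ref{lem:link}, a movable subset of $\Lambda(e)$ contains both or neither of $c_{v,v}$ and $c_{w,w}$.

Let $E_n$ be the union of the $\Lambda(e)$ over all edges of $G_n$. Each index occurring in $E_n$ has time in $\frac18\bZ$. It lies within $\frac14$ of a unique vertex on its strand, to which we say it \defn{belongs}. The two indices of a symbol of kind $c$ belong to equal or adjacent vertices, so their times differ by at most $2$. There is a constant $\lambda$, independent of $K$ and $n$, that bounds both the size of $\Lambda(e)$ and the number of symbols of $E_n$ with an index belonging to a given vertex.

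\textit{Step 2: an embedding.} Consider the lower set of $\cM^{\circ}$ generated by the finite sets of points named in $E_{n'}$, as $n'$ ranges over the integers $\ge n$. These lower sets decrease with $n$, so they stabilize. We may therefore fix $n$ such that every finite set of points named in $E_n$ has a $\Gamma$-translate named in $E_{n'}$, for arbitrarily large $n'$.

Let $G$ be the subgraph of $G_n$ induced on the times $1,\ldots,pn$. It is connected, and has a rung between any two strands. Let $\Lambda$ be the union of the $\Lambda(e)$ over the edges of $G$, and let $z_m$ be the tuple named by the shift of $\Lambda$ through $2mpn$. All these shifts lie in $E_n$. Choose $M \ge 20$ so that, for each edge $e$ of $G$ and each non-movable subset of $\Lambda(e)$, the failure of movability is visible over $M-1$ outer terms on each side.

Translate a very long stretch of the sequence $(z_m)$ into $E_{n'}$, with $n'$ large, and choose a symbol of $E_{n'}$ to name each image. We now apply Ramsey's theorem, with a number of colors that does not depend on $n'$. It yields tuples of symbols $y_{-M},\ldots,y_M$ from $E_{n'}$, each indexed by $\Lambda$, that name a conjugate of $(z_{-M},\ldots,z_M)$ and are homogeneous in the following sense. For $x \in \Lambda$, the kind of $y_m(x)$ and the strands of its indices do not depend on $m$. Call each of the one or two index positions of $y_m(x)$ a \defn{slot} of $x$, and write $\xi_m$ for the time in the slot $\xi$. Then for any slots $\xi$ and $\eta$, the sign of $\xi_m-\eta_{m'}$ depends only on the sign of $m-m'$.

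For a vertex $v$ of $G$, choose an index of $y_0(c_{v,v})$, and let $\theta(v)$ be the vertex of $G_{n'}$ to which it belongs. The points $c_{v,v}$ are distinct, so the fibers of $\theta$ have size at most $\lambda$.

\textit{Step 3: if $e=\{v,w\}$ is an edge of $G$, then $\theta(v)$ and $\theta(w)$ are at distance at most $10\lambda$.} For distinct $x,x' \in \Lambda(e)$, draw an arrow $x \to x'$ if there are slots $\xi$ of $x$ and $\eta$ of $x'$, on the same side and the same strand, such that
\[
\sgn(\xi_0-\eta_0) \ne \sgn(\xi_1-\eta_0).
\]
Suppose that no arrow leaves $S \subset \Lambda(e)$. In the tuple $y_0|_{\Lambda(e)}$, replace the entries indexed by $S$ with those of $y_1$. This changes no order relation within the tuple, and none with the $y_m$ for $m \ne 0,1$. By \eqref{eq:array} and the choice of $M$, the set $S$ is movable. It follows that each of $c_{v,v}$ and $c_{w,w}$ can be reached from the other, so they lie on a closed walk with at most $2\lambda$ arrows.

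Consider an arrow, witnessed by $\xi$ and $\eta$. The sequence $(\xi_m)$ is not constant, so it is strictly monotone. If it increases, then $\xi_0 \le \eta_0 \le \xi_1<\xi_2 \le \eta_2$, and $(\eta_m)$ increases too. The decreasing case is symmetric. Next, if one slot of a coordinate is strictly monotone, then any other slot of it is strictly monotone in the same direction: otherwise their difference, which stays in $[-2,2]$, would change by at least $2M/8 \ge 5$. Thus all slots on the walk move in one direction, say upward.

Follow the times at $m=0$ around the walk. An arrow never lowers the time, and passing between two slots of one coordinate changes it by at most $2$. The total rise along the arrows is therefore at most $4\lambda$. An arrow with rise $r$ stays on one strand, and so covers distance at most $r+1$ in $G_{n'}$. A change of slot covers distance at most $1$. The walk thus covers total distance at most $8\lambda$ in $G_{n'}$. It passes within distance $1$ of both $\theta(v)$ and $\theta(w)$, which proves the claim.

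\textit{Step 4: bounding $K$.} Join $\theta(v)$ to $\theta(w)$ by a geodesic for each edge $\{v,w\}$ of $G$. The union of these geodesics is connected and has size bounded independently of $n'$. Since $n'$ is large, it is a tree. Let $H_j \subset G$ consist of strand $j$ and the rungs meeting it. The $H_j$ are connected, any two of them meet, and no vertex lies in more than two of them. The geodesics coming from $H_j$ form a subtree $T_j$. These subtrees meet pairwise, so they have a common vertex $u$, by the Helly property of trees. Each $H_j$ therefore has a vertex whose image is within distance $10\lambda$ of $u$. Hence
\[
K \le 2\lambda \cdot 3^{10\lambda+1}.
\]
As $K$ was arbitrary, this is a contradiction, and Theorem~\ref{thm:nec} is proved. \qed

\section{Pieces} \label{s:pieces}

\emph{In \S\ref{s:pieces} and \S\ref{s:trees} we assume that $\Omega$ is monadically NIP.}

\subsection{The basic objects}

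A finite set $B \subset \Omega$ is a \defn{base} of $D \subset \Omega^n$ if $D$ has finitely many $\Gamma_B$-translates. Let $\Gamma^{\circ}_B$ be the subgroup of $\Gamma_B$ that preserves every relation with base $B$. The next lemma is standard.

\begin{lemma} \label{lem:strong}
The group $\Gamma_B^{\circ}$ is oligomorphic, and every relation with base $B$ is definable.
\end{lemma}

\begin{proof}
There are only finitely many $\Gamma_B$-invariant equivalence relations on $\Omega^n$. Among those with finitely many classes there is thus a finest one, $E_n$. The sets with base $B$ are exactly the unions of $E_n$-classes. They are definable over $B$ and a set of representatives.

Suppose that $x$ and $x'$ are $E_n$-equivalent, and let $c \in \Omega$. The projection to $\Omega^n$ of the $E_{n+1}$-class of $(x,c)$ has base $B$, so it contains $x'$. Thus $(x,c)$ is equivalent to some $(x',c')$. By back-and-forth, there is a permutation of $\Omega$ that takes $x$ to $x'$ and preserves all relations with base $B$. These relations include the $\Gamma_B$-orbits, so the permutation lies in $\Gamma_B^{\circ}$.
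\end{proof}

For $X \subset \Omega$, let $\Gamma[X]$ be the subgroup of $\Gamma$ that fixes every point outside of $X$.

\begin{definition}
A \defn{piece} is a definable set $X \subset \Omega$ on which $\Gamma[X]$ acts oligomorphically.
\end{definition}

For example, intervals are pieces of $(\bQ,<)$.

\begin{lemma} \label{lem:piece}
For a $B$-definable set $X \subset \Omega$, the following are equivalent:
\begin{enumerate}
\item $X$ is a piece.
\item For each $n$, the tuples in $X^n$ have finitely many types over $\Omega \setminus X$.
\item Every element of $\Gamma_B^{\circ}$ agrees on $X$ with an element of $\Gamma[X]$.
\item In $\MM$, no point outside of $X$ cuts a $\bQ$-indexed sequence of tuples from $X$ that is indiscernible over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sim_n$ be the relation on $X^n$ of having the same type over the complement of $X$. It is an intersection of $B$-definable equivalence relations, one for each formula. Only finitely many of these are distinct, so a single formula over $B$ defines $\sim_n$ in both $\Omega$ and $\MM$.

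Clearly (a) implies (b). If (b) holds, then each $g \in \Gamma_B^{\circ}$ preserves every $\sim_n$-class, so $g|_X$ extended by the identity is an automorphism. This is (c), which implies (a) by Lemma~\ref{lem:strong}.

Assume (b), and take a sequence as in (d). By the pigeonhole principle and indiscernibility over $B$, two increasing subsequences of equal finite length have the same type over the complement of $X$ whenever one lies entirely before the other. Any two such subsequences lie before a third, so (d) follows. Conversely, if (b) fails, then Ramsey's theorem and compactness give a sequence of pairwise inequivalent tuples that is indiscernible over $B$. By (T), some point outside of $X$ cuts it.
\end{proof}

\begin{lemma} \label{lem:calculus}
Pieces have the following properties.
\begin{enumerate}
\item They form a Boolean algebra that contains the finite sets.
\item Let $X$ be a piece and $D$ a finite list of definable relations. The $\Gamma$-translates of $D$ that consist of relations on $X$ form finitely many $\Gamma[X]$-orbits.
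\item If $X \subset \Omega$ has base $B$, and $Y$ is a piece with base $C$, then $X \cap Y$ has base $C \cup (B \cap Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Finite sets are clearly pieces. Condition (c) of Lemma~\ref{lem:piece} passes to complements, and condition (d), for a common $B$, passes to intersections.

(b) Let $X$ be $B$-definable. The translates of $D$ are parametrized by tuples, so they form finitely many $\Gamma_B^{\circ}$-orbits. Now apply Lemma~\ref{lem:piece}(c).

(c) Let $H$ be the stabilizer of $Y$ in $\Gamma_{C \cup (B \cap Y)}$, a subgroup of finite index. Let $b$ enumerate $B \setminus Y$. By (a), the tuples $hb$ with $h \in H$ meet finitely many $\Gamma[\Omega \setminus Y]$-orbits; choose representatives $h_1b,\ldots,h_rb$. Given $h \in H$, there are $i$ and $u \in \Gamma[\Omega \setminus Y]$ with $uhb=h_ib$. Then $uh \in h_i\Gamma_B$, and $h(X \cap Y)=uhX \cap Y$. This leaves finitely many possibilities for $h(X \cap Y)$.
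\end{proof}

\begin{definition}
A \defn{regular partition} of a piece is a partition into non-empty pieces, given by a definable equivalence relation, with finitely many parts designated \defn{exceptional}. The other parts are \defn{ordinary}. We require that there be either no ordinary parts or infinitely many, and that any two ordinary parts $Z \ne Z'$ be interchanged by an element of $\Gamma[Z \cup Z']$.
\end{definition}

\subsection{Separating an indiscernible sequence}

Call a finite set $B \subset \Omega$ \defn{separable} if there are an integer $f$ and a regular partition of $\Omega$ such that:
\begin{itemize}
\item[(S1)] Each part has a base of size at most $f$, and omits more than $f$ points of $B$.
\item[(S2)] Each piece either contains all but finitely many parts, or meets only finitely many.
\end{itemize}

\begin{proposition} \label{prop:sep}
Every indiscernible sequence $I=(a_t)_{t \in \bQ}$ of distinct points of $\Omega$ has a separable finite subset.
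\end{proposition}

A set is an \defn{indiscernible set over $E$} if all tuples of distinct elements of it, of any given length, have the same type over $E$. The proof has two cases. In both we work in $\MM$.

\begin{proof}[Proof when $I$ is not an indiscernible set]
There are indices $t_1<\cdots<t_r$ in $(-1,1)$, and $j<r$, such that exchanging $a_{t_j}$ and $a_{t_{j+1}}$ changes the type of $(a_{t_1},\ldots,a_{t_r})$. Put $F=\{a_{-2},a_{t_1},\ldots,a_{t_r},a_2\}$. Write $I_U$ for the subsequence indexed by $U \subset \bQ$. Let $H$ be the set of points that cut $I_U$ for every open interval $U \supset [-1,1]$. Let $X$ be the set of points all of whose conjugates over $F$ lie in $H$. It is invariant over $F$, and hence $F$-definable.

If $|t|>1$ then $a_t \notin X$. If $t_j<t<t_{j+1}$ then $a_t \in X$. Indeed, any conjugate of $a_t$ over $F$ distinguishes the two increasing tuples obtained from $(a_{t_1},\ldots,a_{t_r})$ by omitting $a_{t_j}$ or $a_{t_{j+1}}$. Thus $X$ and its complement each contain infinitely many terms of $I$. If $X$ is a piece, the partition into these two exceptional parts proves the proposition, with $f=|F|$.

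We verify Lemma~\ref{lem:piece}(d). Let $J$ be a $\bQ$-indexed sequence of tuples from $X$, indiscernible over $F$, and let $y$ cut $J$. These hypotheses are invariant over $F$, so it suffices to prove $y \in H$.

First, $J$ and $I_{(1,\infty)}$ are mutually indiscernible. Indeed, for $u>1$, an entry of $J$ cuts $I_{(-\infty,u)}$, so by (D) it does not cut $I_{(u,\infty)}$. It therefore does not cut $I_{(1,\infty)}$, and (T) shows that $I_{(1,\infty)}$ is indiscernible over $J$. Since $a_2$ does not cut $J$, no $a_t$ with $t>1$ does. So $J$ is indiscernible over $I_{(1,\infty)}$, by (T). In the same way, $J$ and $I_{(-\infty,-1)}$ are mutually indiscernible.

Suppose that $y$ does not cut $I_U$, for some open interval $U \supset [-1,1]$. Choose an order automorphism $\sigma$ of $U$ with $\sigma(-1)>1$. Extend $a_t \mapsto a_{\sigma(t)}$ to an automorphism $\sigma$ of $\MM$ fixing $y$. Choose $u$ with $1<u<\sigma(-1)$, and put $V=U \cap (u,\infty)$. Since $\sigma^{-1}V \supset [-1,1]$, each entry of $\sigma J$ cuts $I_V$. By (D) it does not cut $J$, and so $J$ is indiscernible over $\sigma J$ by (T). We have $\sigma^{-1}(1)<-1$, so the mirror argument shows that $J$ is indiscernible over $\sigma^{-1}J$. Thus $J$ and $\sigma J$ are mutually indiscernible. Both are cut by $y$, contradicting (D).
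\end{proof}

\begin{proof}[Proof when $I$ is an indiscernible set]
In this proof, indiscernible sets are countably infinite sets of points. Say that $c$ \defn{disturbs} an indiscernible set if it is not an indiscernible set over $c$. Then two \emph{disjoint} tuples of distinct elements have different types over $c$, so $c$ cuts the set in a suitable ordering of type $\bQ$. Hence (T) and (D) hold for indiscernible sets, with ``disturbs'' in place of ``cuts.'' In particular, no point disturbs two disjoint infinite subsets of an indiscernible set.

\textit{Step 1: if $J$ is an indiscernible set and $c$ is a point, then $c$ does not disturb $J \setminus \{a\}$ for some $a \in J$.} A disturbance is witnessed by a finite subset, and there cannot be two disjoint witnesses. So there is a finite $G \subset J$ such that $J \setminus G$ is undisturbed; take $G$ minimal. Let $a \in G$. Then $(J \setminus G) \cup \{a\}$ is disturbed, while $J \setminus G$ is an indiscernible set over $\{a,c\}$ by (T). Hence $U \cup \{a\}$ is disturbed for every infinite $U \subset J \setminus G$. Two elements of $G$ would give two disjoint disturbed sets, so $|G| \le 1$.

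By (T), for every finite $E$ some cofinite subset of $J$ is an indiscernible set over $E$. The types over $E$ of its elements fit together into a complete type $\lim J$ over $\MM$. Infinite subsets of $J$ have the same limit. Put $p=\lim I$, and let $F$ consist of three elements of $I$.

\textit{Step 2: $p$ is invariant under $\Aut(\MM/F)$.} Let $I'$ be a conjugate of $I$ over $F$. We must show $\lim I=\lim I'$, which is clear if $I \cap I'$ is infinite. Assume it is finite. For $u \in I \setminus I'$, choose $\alpha(u) \in I'$ such that $u$ does not disturb $I' \setminus \{\alpha(u)\}$. Define $\beta(v) \in I$ for $v \in I' \setminus I$ likewise.

Pass to infinite subsets on which $\alpha$ and $\beta$ are each constant or injective. Choosing elements from these alternately, we find infinite sets $U \subset I \setminus I'$ and $V \subset I' \setminus I$ such that $\alpha(U) \cap V=\emptyset$, $\beta(V) \cap U=\emptyset$, and each of $\alpha(U)$ and $\beta(V)$ contains at most one point of $F$. Let $a \in F$ lie in neither. By (T), $U \cup \{a\}$ is an indiscernible set over $V$, and $V \cup \{a\}$ is one over $U$.

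In a tuple of distinct points of $U \cup V$, we can now replace an entry from $U$ by $a$, and then $a$ by an unused element of $V$, without changing the type. Repeating this shows that $U \cup V$ is an indiscernible set. Thus $\lim I=\lim (U \cup V)=\lim I'$.

\textit{Step 3: the partition.} Call $a$ \defn{generic over $E$} if it realizes the restriction of $p$ to $F \cup E$, and \defn{generic} if this holds for $E=\emptyset$. A \defn{Morley sequence over $E$} is a sequence $e_1,e_2,\ldots$ in which each term is generic over $E$ and the earlier terms. By Step~2, the type of such a sequence over $F \cup E$ depends only on its length. For finite $E$, some cofinite subset of $I$ is a Morley sequence over $E$ in every enumeration. Hence, for any $E$, an infinite Morley sequence over $E$ is an indiscernible set over $F \cup E$. It is conjugate over $F$ to $I \setminus F$, so its limit is $p$. We claim:
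\begin{equation} \label{eq:generic}
\text{A generic point that is generic over each point of $E$ is generic over $E$.}
\end{equation}
Indeed, let $a$ be such a point, and follow it by an infinite Morley sequence over $E \cup \{a\}$. The result is a Morley sequence over each point of $E$. By (T), it is an indiscernible set over $F \cup E$. As its limit is $p$, the claim follows.

For generic $a$, let $Z(a)$ be the set of points over which $a$ is not generic. It is definable over $F \cup \{a\}$, contains $a$, and misses $F$. If $a'$ is generic over $a$, then $a,a'$ begins an infinite Morley sequence, and Step~1 and (T) give $Z(a) \cap Z(a')=\emptyset$. It follows that $a' \in Z(a)$ defines an equivalence relation $\sim$ on generic points.

If $a \sim a'$ then $Z(a)=Z(a')$. To see this, suppose $c \in Z(a) \setminus Z(a')$. Choose $a''$ generic over $\{a',c\}$, and an automorphism $g$ fixing $F \cup \{c\}$ with $ga'=a''$. Then $c \in Z(a) \cap Z(ga)$, so $a' \sim a \sim ga \sim a''$, which is false.

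The sets $Z(a)$, which we call \defn{classes}, therefore partition an $F$-definable set $W$, and the corresponding equivalence relation is $F$-definable. We take the classes, restricted to $\Omega$, as our ordinary parts. The set $\Omega \setminus W$, if non-empty, is the one exceptional part. The points of $I \setminus F$ lie in distinct classes, so any six of them satisfy (S1) with $f=4$.

\textit{Step 4: the parts are pieces.} Let $Y$ be $W$ or a class. Let $J$ be a $\bQ$-indexed sequence of tuples from $Y$, indiscernible over $F$, and suppose that $y \notin Y$ cuts $J$. Choose one generic point in each class that meets $J$, and list these points as $e$. By \eqref{eq:generic}, $e$ is a finite or infinite Morley sequence over $y$. Let $e'$ be a Morley sequence of the same length over $e \cup \{y\}$. There is an automorphism $\sigma$ fixing $F \cup \{y\}$ with $\sigma e=e'$. No class meets both $J$ and $\sigma J$.

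Let $c$ be an entry of $\sigma J$, lying in $Z(a)$. By \eqref{eq:generic}, $a$ is generic over $J$, so it begins an infinite Morley sequence $L$ over $J$. Then $L$ is an indiscernible set over $J$. Also, $J$ is indiscernible over $L$, because it is indiscernible over $F$ and $p$ is invariant over $F$. The point $c$ disturbs $L$, since otherwise $a$ would be generic over $c$ by (T). By (D), $c$ does not cut $J$. Thus $J$ is indiscernible over $\sigma J$. By symmetry the two sequences are mutually indiscernible, and $y$ cuts both. This contradicts (D). Hence $Y$ is a piece, by Lemma~\ref{lem:piece}, and $\Omega \setminus W$ is one by Lemma~\ref{lem:calculus}(a).

\textit{Step 5: the partition is regular.} Let $a,a' \in \Omega$ be inequivalent generic points, and let $Y \subset \Omega$ be the union of their classes. This is a piece. By \eqref{eq:generic}, both $(a,a')$ and $(a',a)$ are Morley sequences over $\Omega \setminus Y$, so they have the same type over this set. We extend the transposition of $a$ and $a'$ by back-and-forth.

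Suppose $x,x' \in Y^n$ begin with $(a,a')$ and $(a',a)$, and have the same type over $\Omega \setminus Y$. Let $c \in Y$. Choose a finite set $D$, with $F \subset D \subset \Omega \setminus Y$, that distinguishes the finitely many types over $\Omega \setminus Y$ realized in $Y^{n+1}$. Some $g \in \Gamma_D$ takes $x$ to $x'$, and any such $g$ preserves $Y$. So $(x,c)$ and $(x',gc)$ have the same type over $\Omega \setminus Y$. In the limit we obtain an element of $\Gamma[Y]$ that interchanges $a$ and $a'$. It fixes $F$, so it interchanges their classes.

\textit{Step 6: condition (S2).} Let $X$ be a piece, definable over $B \supset F$. Replacing $X$ by its complement if needed, we may assume that it contains all points generic over $B$. Let $Z(a)$ be a class that misses $B$. By \eqref{eq:generic}, $a$ begins an infinite Morley sequence over $B$, and this sequence lies in $X$. Each point of $Z(a)$ disturbs it, so $Z(a) \subset X$ by Lemma~\ref{lem:piece}(d).
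\end{proof}

\subsection{Splittings}

The next proposition is the structural result on which the rest of the proof is built.

\begin{proposition} \label{prop:split}
There is a $\Gamma$-stable family $\cP$ of non-empty pieces, containing $\Omega$ and forming finitely many orbits, with the following property. For all $X \in \cP$ and $x \in X$, the set $X \setminus \{x\}$ has a regular partition into members of $\cP$.
\end{proposition}

\begin{proof}
Separability is $\Gamma$-invariant and passes to finite supersets. If there were arbitrarily large non-separable sets, Ramsey's theorem and compactness would give a sequence contradicting Proposition~\ref{prop:sep}. So there is $\kappa$ such that every set of size $\kappa+1$ is separable. Let $\cP$ consist of the non-empty pieces with a base of size at most $\kappa$. By Lemma~\ref{lem:strong}, it has finitely many orbits.

Let $X \in \cP$ and $x \in X$. The piece $X'=X \setminus \{x\}$ has a base $B$ of size $\kappa+1$. Take $f$ and a partition witnessing that $B$ is separable. For each part $Y$, Lemma~\ref{lem:calculus} shows that $X' \cap Y$ is a piece with a base of size at most
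\[
f+(\kappa+1)-(f+1)=\kappa.
\]
The non-empty sets $X' \cap Y$ partition $X'$. Declare those of them that are ordinary parts of the original partition to be ordinary, and the rest to be exceptional. By (S2), this partition is regular.
\end{proof}

Fix $\cP$. Its members are definable, so $\Gamma$ has finitely many orbits on each $\cP^n$. A \defn{splitting} of $X \in \cP$ consists of a point $x \in X$, a regular partition of $X \setminus \{x\}$ into members of $\cP$, and an ordering of the exceptional parts. Choose one splitting for each orbit of pairs $(X,x)$, and call all $\Gamma$-translates of these \defn{standard}. By Lemma~\ref{lem:calculus}(b), the group $\Gamma[X]$ has finitely many orbits on the standard splittings of $X$, and on the members of $\cP$ contained in $X$.

We record how to handle ordinary parts. Given a splitting that has some, fix an ordinary part $Z_0$. For every other ordinary part $Z$, fix $\tau_Z \in \Gamma[Z \cup Z_0]$ that interchanges $Z$ and $Z_0$.

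\begin{lemma} \label{lem:exchange}
Consider a splitting of $X$ that has ordinary parts.
\begin{enumerate}
\item Any finite set of ordinary parts can be moved off any other by an element of $\Gamma[X]$ that preserves the splitting.
\item Let $Z_0,Z_1,\ldots,Z_r,Z'_1,\ldots,Z'_r$ be distinct ordinary parts, and let $h_1,\ldots,h_r \in \Gamma[Z_0]$. Some element of $\Gamma$, supported on these parts, agrees with $\tau_{Z'_j}^{-1}h_j\tau_{Z_j}$ on $Z_j$ for each $j \ge 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use a product of interchanges. For (b), multiply the $r$ given elements. The $j$th takes $Z_j$ to $Z'_j$ and is supported on $Z_0 \cup Z_j \cup Z'_j$, so the others fix $Z_j \cup Z'_j$ pointwise.
\end{proof}

\begin{proposition} \label{prop:profile}
The number of $\Gamma$-orbits on $n$-element subsets of $\Omega$ is at most exponential in $n$.
\end{proposition}

\begin{proof}
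Let $u(n)$ be the maximum, over $X \in \cP$, of the number of $\Gamma[X]$-orbits on $n$-element subsets of $X$. Choose $c$ greater than the number of $\Gamma[X]$-orbits of standard splittings of any $X$, and greater than the number of exceptional parts in any standard splitting.

Take representatives for the $\Gamma[X]$-orbits of $n$-element subsets of $X$, where $n \ge 1$. After translating, each representative $A$ contains the distinguished point of one of at most $c$ fixed splittings; assign it to that splitting. By Lemma~\ref{lem:exchange}(a), we may assume that the representatives assigned to one splitting avoid $Z_0$, and that no two of them meet the same ordinary part.

For each exceptional part $Z$ meeting $A$, record $Z$ and the $\Gamma[Z]$-orbit of $A \cap Z$. For each ordinary part $Z$ meeting $A$, record only the $\Gamma[Z_0]$-orbit of $\tau_Z(A \cap Z)$. By Lemma~\ref{lem:exchange}(b), the splitting and this list determine the representative. Hence
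\[
u(n) \le c \sum_{r \ge 0} \; \sum_{\substack{n_1+\cdots+n_r=n-1 \\ n_j \ge 1}} \; \prod_{j=1}^r c\,u(n_j).
\]
By induction, $c\,u(n)$ is at most $c^{2n}$ times the number of rooted plane trees with $n$ vertices. Thus $u(n) \le (4c^2)^n$.
\end{proof}

\section{Trees} \label{s:trees}

In this section we prove the following result.

\begin{theorem} \label{thm:higman}
If $\Omega$ is monadically NIP then $\cC(\Gamma,\Omega)$ admits Higman orders.
\end{theorem}

Repeated splitting arranges any finite set in a tree, and so orders it. The usual proof of Kruskal's theorem does not apply directly. The reason is that two subsets of a part $Z \subset X$ can be conjugate under $\Gamma[X]$ without being conjugate under $\Gamma[Z]$. We get around this by moving the set so that, at suitable places in the tree, no such loss of information occurs.

\subsection{Dense chains}

Call a triple $(X,X',Y)$ of members of $\cP$ \defn{dense} if it equals $(W_0,W_1,W_2)$ for some family $(W_t)_{t \in \bQ}$ in $\cP$ such that $W_s \supset W_t$ for $s<t$, and such that all the pairs $(W_s,W_t)$ with $s<t$ are $\Gamma$-conjugate.

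\begin{lemma} \label{lem:gap}
For a dense triple $(X,X',Y)$, there is $Y' \in \cP$ with $Y' \subset Y$ such that:
\begin{enumerate}
\item Tuples from $Y'$ that are $\Gamma[X]$-conjugate are $\Gamma[Y]$-conjugate.
\item For every finite $A \subset \Omega$ there is $h \in \Gamma[X']$ such that each point of $A$ is either sent into $Y'$, or lies outside of $Y$ and is fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Y'=W_3$. For each $n$, the number of $\Gamma[W_s]$-orbits that meet $W_t^n$ is finite, and is the same for all $s<t$. Thus $\Gamma[Y]$ and the larger group $\Gamma[X]$ divide $(Y')^n$ into equally many classes, which gives (a).

As $A$ is finite, there are $1<s<t<2$ with $A \cap W_s \subset W_t$. By the same count, every $\Gamma[W_s]$-orbit that meets $W_t^n$ also meets $W_3^n$. So some $h \in \Gamma[W_s]$ sends $A \cap W_s$ into $Y'$, which gives (b).
\end{proof}

\begin{lemma} \label{lem:dense}
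There is $N$ such that every chain $X_0 \supset \cdots \supset X_N$ in $\cP$ contains a dense triple $(X_i,X_l,X_d)$ with $i+2 \le l<d$.
\end{lemma}

\begin{proof}
Otherwise, keeping every second term, we get arbitrarily long chains that contain no dense triple. By Ramsey's theorem and K\"onig's lemma, there are then orbits $O_n \subset \cP^n$ of such chains, for $n \ge 1$, such that all subchains of a member of $O_n$ with $m$ terms lie in $O_m$. Adding one term at a time, we construct $(W_t)_{t \in \bQ}$ with all increasing $n$-tuples in $O_n$. But then $(W_0,W_1,W_2) \in O_3$ is dense.
\end{proof}

A \defn{flag of length $d$} is a chain $\bX=(X_0 \supset \cdots \supset X_d)$ in $\cP$ with $d \le N$. It is \defn{terminal} if $(X_i,X_l,X_d)$ is dense for some $i$ and $l$ with $i+2 \le l<d$. For each terminal flag we fix such $i$ and $l$, and call $i$ its \defn{index}. A flag is \defn{reduced} if no proper initial segment of it is terminal. By Lemma~\ref{lem:dense}, a reduced flag that is not terminal has length less than $N$.

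\subsection{Constructing trees}

\begin{definition}
A \defn{partial tree} $T$ on the flag $\bX=(X_0,\ldots,X_d)$ is a finite rooted tree with a \defn{support} $|T| \subset X_d$. These are defined recursively, and the root takes one of three forms.
\begin{itemize}
\item A \defn{branch} consists of a standard splitting of $X_d$, with point $x$; a list $Z_1,\ldots,Z_r$ of distinct parts, with $r \ge 0$, in which the exceptional ones come first and in their given order; and a partial tree $T_j$ on each flag $(\bX,Z_j)$. The support is $\{x\} \cup |T_1| \cup \cdots \cup |T_r|$.
\item A \defn{jump of index $i$}, where $0 \le i<d$, consists of a member $Y' \subset X_d$ of $\cP$ and a partial tree $T'$ on $(X_0,\ldots,X_i,Y')$. We require that $\Gamma[X_i]$-conjugate tuples from $Y'$ be $\Gamma[X_d]$-conjugate. The support is $|T'|$.
\item A \defn{stub} is allowed only when $\bX$ is terminal. It has no children, its index is that of $\bX$, and its support is $X_d$.
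\end{itemize}
A \defn{tree} is a partial tree without stubs. Its support is finite, and is totally ordered by putting $x<|T_1|<\cdots<|T_r|$ at each branch.
\end{definition}

The group $\Gamma$ acts on the set of all trees. Distinct stubs of a partial tree have disjoint supports, since they lie below different parts of some branch.

\begin{proposition} \label{prop:exist}
Let $\bX$ be a reduced flag of length $d$, and let $A \subset X_d$ be finite. There are $g \in \Gamma[X_d]$ and a partial tree $T$ on $\bX$ such that $gA \subset |T|$, all stubs of $T$ have index at most $d-2$, and all jumps of $T$ have index at least $d-1$.
\end{proposition}

\begin{proof}
We use descending induction on $d$ and, for fixed $d$, induction on the size of $A$. If $\bX$ is terminal, take a stub. If $A$ is empty, take a branch without children. Otherwise, choose a standard splitting of $X_d$ whose point $x$ lies in $A$.

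For each part $Z$ meeting $A$, apply the inductive hypothesis to $A \cap Z$ and the reduced flag $(\bX,Z)$. The resulting group elements have disjoint supports. After translating $A$ by their product, we have a partial tree $T$, rooted at a branch, with $x \in A \subset |T|$. Its stubs have index at most $d-1$, and its jumps have index at least $d$. So every node other than the root has a flag that begins with $\bX$, and whose later terms lie in a part of the splitting.

It remains to remove the stubs of index $d-1$. The support $Y$ of such a stub occurs in a dense triple $(X_{d-1},X',Y)$, where $X'$ is in position at least $d+1$ of its flag. Thus $X' \subset X_d \setminus \{x\}$. Let $Y'$ be as in Lemma~\ref{lem:gap}, and replace $A$ by the translate given by part (b) of that lemma. We still have $x \in A \subset |T|$, and now $A \cap Y \subset Y'$. No other stub has gained a point. Treating these stubs in turn, we arrange that $A \cap Y \subset Y'$ for all of them.

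For each of these stubs, $A \cap Y$ is smaller than $A$, as it omits $x$. The flag $(X_0,\ldots,X_{d-1},Y')$ is reduced and has length $d$. By induction, an element of $\Gamma[Y']$ moves $A \cap Y$ into the support of a partial tree on this flag that satisfies the required bounds on indices. Apply this element, which fixes the rest of $A$. Then replace the stub by a jump of index $d-1$ to that partial tree, as Lemma~\ref{lem:gap}(a) permits.
\end{proof}

\subsection{Trees are well-quasi-ordered}

Fix a wqo $Q$. A \defn{labeled tree} is a tree $T$ with a map $|T| \to Q$. For labeled trees with supports in $X$, write $T \le_X T'$ if some element of $\Gamma[X]$ maps $|T|$ into $|T'|$, preserving the order and weakly increasing the labels. If both supports lie in $Z \subset X$, then $T \le_Z T'$ implies $T \le_X T'$.

We identify each node with the labeled subtree rooted there. Let $T$ be a tree on a flag $\bX$ of length $d$. An \defn{exit} of $T$ is a jump of index less than $d$ that has no such jump as a proper ancestor. Every node that is not a proper descendant of an exit has a flag beginning with $\bX$.

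\begin{proposition} \label{prop:wqo}
Let $\cT$ be a set of labeled trees on the flag $\bX=(X_0,\ldots,X_d)$. Suppose that, for each $i<d$, the exits of index $i$ of members of $\cT$ are wqo under $\le_{X_i}$. Then $\cT$ is wqo under $\le_{X_d}$.
\end{proposition}

\begin{proof}
We use descending induction on $d$. Put $X=X_d$. Translation by $\Gamma[X]$ fixes $\bX$, and takes each subtree to one that is equivalent under every $\le_{X_i}$. We may therefore assume that $\cT$ is $\Gamma[X]$-stable. We may also treat the two kinds of root separately.

Suppose that all roots are jumps. They are then exits. Given a sequence in $\cT$, we can translate its terms and pass to a subsequence so that they all have the same index $i$ and the same piece $Y'$. By the definition of a jump, $\le_{X_i}$ and $\le_X$ agree on these trees. So the sequence is not bad.

Now suppose that all roots are branches. Let $\cU$ be the set of subtrees of members of $\cT$ that have a flag of length $d+1$ and are not proper descendants of an exit. This set is $\Gamma[X]$-stable and contains the children of the roots. (It is empty if $d=N$.) Each $U \in \cU$ has a flag of the form $(\bX,Z)$, and its exits are of two sorts:
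\begin{itemize}
\item An exit of $U$ of index less than $d$ is an exit of a member of $\cT$.
\item An exit of $U$ of index $d$ has the same ordered, labeled support as its child. This child is a proper subtree of $U$, and belongs to $\cU$.
\end{itemize}

We claim that $\cU$ is wqo under $\le_X$. If not, choose a bad sequence $U_1,U_2,\ldots$ in which each $U_n$ has as few nodes as possible, given its predecessors. Let $\cU'$ be the set of members of $\cU$ that are proper subtrees of some $U_n$. Then $\cU'$ is wqo under $\le_X$. Indeed, suppose $V_1,V_2,\ldots$ is bad, with $V_j$ a proper subtree of $U_{n_j}$. Discard initial terms so that $n_1$ is the least of the $n_j$. Since $V_j \le_X U_{n_j}$, the sequence $U_1,\ldots,U_{n_1-1},V_1,V_2,\ldots$ is bad, contrary to the choice of $U_{n_1}$.

It follows that, for each $i \le d$, the exits of index $i$ of the $U_n$ are wqo under $\le_{X_i}$. After translating by $\Gamma[X]$ and passing to a subsequence, the $U_n$ have a common flag $(\bX,Z)$. By induction they are wqo under $\le_Z$, and hence under $\le_X$. This contradiction proves the claim.

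The claim supplies the hypothesis on exits of index $d$ for the whole of $\cU$. Applying the inductive hypothesis again, we find that for each $Z$ the members of $\cU$ with flag $(\bX,Z)$ are wqo under $\le_Z$.

Finally, let $T_1,T_2,\ldots$ be a sequence in $\cT$. After translating and passing to a subsequence, all the roots use the same splitting and list the same exceptional parts. If there are ordinary parts, Lemma~\ref{lem:exchange}(a) lets us assume that $Z_0$ is never listed and that no ordinary part is listed by two of the $T_n$. Attach to $T_n$ the following data:
\begin{itemize}
\item the label of the distinguished point $x$;
\item the child at each listed exceptional part $Z$, compared by $\le_Z$;
\item the word formed by the $\tau_Z$-translates of the children at the listed ordinary parts $Z$, with letters compared by $\le_{Z_0}$.
\end{itemize}
By the lemmas of Dickson and Higman, there are $m<n$ such that the data of $T_m$ lie below those of $T_n$. The comparison gives an element of $\Gamma[Z]$ for each listed exceptional part $Z$. By Lemma~\ref{lem:exchange}(b), it also gives an element, supported on ordinary parts, that realizes the embedding of words. The product of these elements witnesses $T_m \le_X T_n$.
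\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higman}]
Let $A \subset \Omega$ be finite. Apply Proposition~\ref{prop:exist} to the flag $(\Omega)$, of length $0$. No stub can occur, so we get a tree $T_A$ and $g_A \in \Gamma$ with $g_AA \subset |T_A|$. Order $A$ by pulling back the order of $|T_A|$. This choice does not involve labels.

Given a labeling of $A$ by a wqo $Q$, transport it to $g_AA$. Give the other points of $|T_A|$ a new label that is incomparable with all of $Q$. The hypothesis of Proposition~\ref{prop:wqo} is vacuous for $d=0$, so these labeled trees are wqo under $\le_{\Omega}$. A comparison $T_A \le_{\Omega} T_B$ maps $g_AA$ into $g_BB$. It thus gives an order-preserving morphism $A \to B$ that weakly increases labels.
\end{proof}

\section{Noetherianity} \label{s:noeth}

\subsection{Equivariant ideals}

If $\cC$ admits Higman orders, then its order-preserving morphisms form a subcategory that contains every object and is a G-category. Hence $\cC$ is a QG-category.

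\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Clearly (d)$\Rightarrow$(b)$\Rightarrow$(a). Distinct orbits of $n$-element sets are incomparable in $\cM^{\circ}$, so (a) forces $\Gamma$ to be oligomorphic, as does (g). In view of \S\ref{ss:olig}, we get (a)$\Rightarrow$(c) from Theorem~\ref{thm:nec}, (c)$\Rightarrow$(d) from Theorem~\ref{thm:higman}, (c)$\Rightarrow$(g) from Proposition~\ref{prop:profile}, and (g)$\Rightarrow$(c) from Theorem~\ref{thm:BL}.

If (d) holds then $\cC(\Gamma,\Omega)$ is a QG-category, which gives (e) by \cite[Theorems~2.9 and~3.1]{LS}. The implication (e)$\Rightarrow$(f) is trivial, and (f)$\Rightarrow$(a) is \cite[Proposition~3.3]{LS}.
\end{proof}

\subsection{Systems of ideals}

A relational category need not have amalgamation, so it need not have a Fra\"iss\'e limit. The following lemma provides a substitute.

\begin{lemma} \label{lem:limit}
Let $\cC$ be a non-empty relational category such that $\cC[\two]$ is wqo and any two objects embed in a third. Then there is a countable structure $\Omega$ into which every object embeds, such that the poset $\cM^{\circ}$ of $(\Aut(\Omega),\Omega)$ is wqo.
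\end{lemma}

\begin{proof}
Let $\cC_r$ consist of the pairs $(A,a)$ with $a \in |A|^r$, quasi-ordered by embeddings that take tuple to tuple. We first show that $\cC_r$ is wqo. Given a sequence $(A_n,a_n)$, we may assume that the $a_n$ have the same pattern of equalities. Label the entries of $a_n$ by $1$ and all other points by $0$. After passing to a subsequence, we have embeddings $A_1 \to A_2 \to \cdots$ that are bijective on the points labeled $1$. The image of $a_1$ in $A_n$ is a rearrangement of $a_n$. For some $m<n$ the rearrangements agree, and then $A_m \to A_n$ takes $a_m$ to $a_n$. In particular, $\cC_r$ has finitely many isomorphism classes of each size, and so countably many in all.

Call a member of $\cC_r$ \defn{settled} if it lies in only one component. Anything above a settled pair is settled, with the same component. Every pair lies below a settled one: take a component $J$ containing it, choose a member of $J$ outside of each other component, and pass to a common upper bound in $J$.

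We now build a chain $A_1 \subset A_2 \subset \cdots$ of structures isomorphic to objects of $\cC$, with union $\Omega$, such that every tuple $a$ from $\Omega$ satisfies two conditions:
\begin{itemize}
\item $(A_n,a)$ is settled for large $n$, with component $J(a)$, say;
\item every member of $J(a)$ embeds into $(\Omega,a)$.
\end{itemize}
These amount to countably many requirements. Each can be met by enlarging the current $A_n$, using the previous paragraph or the fact that $J(a)$ is directed, and it then remains met. So the chain exists. As $\cC_0$ has only one component, every object embeds into $\Omega$.

Suppose $J(a)=J(a')$. Then $a \mapsto a'$ is a partial isomorphism. Given $c \in \Omega$, choose $n$ with $(A_n,(a,c))$ settled, and embed $(A_n,a)$ into $(\Omega,a')$. The image $c'$ of $c$ satisfies $J(a,c)=J(a',c')$. By back-and-forth, some automorphism of $\Omega$ takes $a$ to $a'$.

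Let $B_1,B_2,\ldots$ be finite subsets of $\Omega$, enumerated by tuples $b_i$. Choose $n_i$ with $(A_{n_i},b_i)$ settled. Since $\cC[\two]$ is wqo, there are $i<j$ and an embedding $\phi \colon A_{n_i} \to A_{n_j}$ with $\phi(B_i) \subset B_j$. Then $J(\phi(b_i))=J(b_i)$, so an automorphism of $\Omega$ maps $B_i$ into $B_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sys}]
Assume (a). The objects of $\cC$ are wqo under embedding, so they are covered by finitely many components. Apply Lemma~\ref{lem:limit} to the full subcategory on each component. Theorem~\ref{thm:eq} gives Higman orders on the finite subsets of the resulting structure $\Omega$. Assign each object of $\cC$ to one component containing it, embed it into the corresponding $\Omega$, and pull back the order. Restrictions of automorphisms of $\Omega$ are embeddings, and a finite union of wqo's is wqo. This proves (c).

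The implications (c)$\Rightarrow$(b)$\Rightarrow$(a) and (e)$\Rightarrow$(f) are clear. We observed (c)$\Rightarrow$(d) above, and (d)$\Rightarrow$(e) is \cite[Theorem~2.9]{LS}. Finally, a bad sequence in $\cC[\two]$ gives a sequence of squarefree monomials. Its initial segments generate a strictly ascending chain of ideal systems. These consist of squarefree monomial ideals, which are radical. Thus (f)$\Rightarrow$(a).
\end{proof}

\subsection{Modules}

Higman orders give a stronger conclusion, by the usual leading term argument (compare \cite{GL} and \cite[Remark~2.11]{LS}). In this subsection, let $k$ be any commutative noetherian ring. Fix $m \ge 1$, and put $R^m_A=k[x_{i,j}]_{i \in |A|,\, j \in [m]}$. A \defn{module system} is a functor assigning to each $A$ an $R^m_A$-module, with semilinear transition maps. For an object $B$, let $P_B(A)$ be the free $R_A^m$-module with basis $e_{\psi}$ indexed by the morphisms $\psi \colon B \to A$. A module system is \defn{finitely generated} if it is a quotient of a finite direct sum of systems $P_B$.

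\begin{proposition} \label{prop:modules}
If $\cC$ admits Higman orders, then the subsystems of any finitely generated module system satisfy ACC.
\end{proposition}

\begin{proof}
It suffices to treat $P_B$. Order the monomials $x^{\alpha}e_{\psi}$ of $P_B(A)$ by comparing first $\psi$ and then $\alpha$, both lexicographically with respect to the chosen orders. This is a well-order. It is compatible with multiplication by monomials and with order-preserving morphisms.

Suppose $N_0 \subsetneq N_1 \subsetneq \cdots$ are subsystems. For $n \ge 1$, choose $A_n$ with $N_n(A_n) \ne N_{n-1}(A_n)$. Then choose $f_n \in N_n(A_n) \setminus N_{n-1}(A_n)$ whose leading monomial $x^{\alpha_n}e_{\psi_n}$ is least. Label $i \in |A_n|$ by the pair consisting of $\alpha_n(i) \in \bN^m$ and the set $\psi_n^{-1}(i)$, with the second entry compared by equality. These labels form a wqo. So there are $n_1<n_2<\cdots$ such that, for $r<s$, an order-preserving morphism takes the leading monomial of $f_{n_r}$ to a divisor of that of $f_{n_s}$.

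As $k$ is noetherian, the leading coefficient of some $f_{n_s}$ is a linear combination of those of the $f_{n_r}$ with $r<s$. We can therefore cancel the leading term of $f_{n_s}$ by an element of $N_{n_s-1}(A_{n_s})$. This contradicts the choice of $f_{n_s}$.
\end{proof}

\subsection{General categories}

Let $k$ be a field again. For general $\FI$-concrete categories, the wqo property depends on the set of labels, as K\v{r}\'{\i}\v{z} and Sgall showed \cite{KS}. The following simple instance shows that the word ``relational'' cannot be deleted from Theorem~\ref{thm:sys}.

\begin{example} \label{ex:levels}
Let $\cC$ have objects $A_n=[n] \times \{0,1,2\}$ for $n \ge 1$, and call the second coordinate the level. Its morphisms are the identities, together with the injections $A_m \to A_n$, for $m<n$, that raise no level and lower at least one. Weighting points by their levels gives an antichain in $\cM(\cC)$. So $R(\cC)$ is not noetherian, by \cite[Proposition~2.3]{LS}.

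However, $\cC[\two]$ is wqo. It suffices to consider a sequence of labeled objects of increasing size. Count the points of each level and label, and pass to a subsequence in which each of the six counts is either constant, or positive and strictly increasing. Every level has a label whose count increases, and two levels must share such a label. Map the first term to the second preserving all labels and levels, except that one point with this label drops from the higher of the two levels to the lower.
\end{example}

A bounded degree statement does hold in general, again without any hypothesis on orders.

\begin{proposition} \label{prop:bounded}
Let $\cC$ be an $\FI$-concrete category with $\cM(\cC)$ wqo. For each $d$, the ideal systems generated in degrees at most $d$ satisfy ACC.
\end{proposition}

\begin{proof}
It suffices to prove, for each $d$, that linear subfunctors of the homogeneous part $A \mapsto (R_A)_d$ satisfy ACC. Order each $|A|$ arbitrarily. Write monomials as $x_{i_1} \cdots x_{i_d}$ with $i_1 \ge \cdots \ge i_d$, and compare them lexicographically. Given a chain $N_0 \subsetneq N_1 \subsetneq \cdots$, choose objects $A_n$ and monic elements $f_n \in N_n(A_n) \setminus N_{n-1}(A_n)$ with least leading monomial. Passing to a subsequence, we may assume that these monomials have the same sequence of non-zero exponents.

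Let $j_1>\cdots>j_r$ index the variables in the leading monomial of $f_n$. Give $j_s$ the weight $r+s$. Give every other point $i$ of $|A_n|$ the weight $\#\{s : j_s>i\}$. For some $m<n$ there is a morphism $\phi \colon A_m \to A_n$ that weakly increases weights. It must take each $j_s$ to its counterpart, and points below $j_s$ to points below that counterpart. So $\phi_*(f_m)$ has the same leading term as $f_n$, and $f_n-\phi_*(f_m)$ contradicts the choice of $f_n$.
\end{proof}

We have not been able to remove the bound on the degree.

\begin{question}
Is $R(\cC)$ noetherian for every $\FI$-concrete category $\cC$ such that $\cM(\cC)$ is wqo?
\end{question}

\end{document}
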